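\documentclass{article}

\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem*{claim}{Claim}
\newtheorem{remark}{Remark}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\newcommand{\N}{\mathbb{N}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cGC}{\mathcal{GC}}
\newcommand{\GCp}{\mathcal{GC}^2_{+}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cFQ}{\mathcal{FQ}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\ALCOIF}{\mathcal{ALCOIF}}
\newcommand{\SHOIF}{\mathcal{SHOIF}}
\newcommand{\fA}{\mathfrak{A}}
\newcommand{\fB}{\mathfrak{B}}
\newcommand{\fD}{\mathfrak{D}}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\fT}{\mathfrak{T}}
\newcommand{\tp}{\mathrm{tp}}
\newcommand{\st}{\mathrm{st}}
\newcommand{\pat}{\mathrm{pat}}
\newcommand{\view}{\mathrm{view}}
\newcommand{\nx}{\mathrm{next}}
\newcommand{\last}{\mathrm{last}}
\newcommand{\at}{\mathrm{at}}
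\newcommand{\ph}{\mathrm{ph}}
\newcommand{\EQ}{\mathrm{eq}}
\newcommand{\LT}{\mathrm{lt}}
\newcommand{\LE}{\mathrm{le}}
\newcommand{\NE}{\mathrm{ne}}

\title{Complexity of Query-Answering in the Guarded Two-Variable
Fragment with Counting and Constants}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
We add individual constants and global counting to the guarded
two-variable fragment with counting. In the resulting logic, answering
unions of conjunctive queries, over all models or over finite models
only, is co-NP-complete in data-complexity and Ackermann-complete in
combined complexity. In the description logic $\SHOIF$, and hence in
OWL~DL, answering conjunctive queries is undecidable.

\vspace{0.2cm}

\noindent
{\bf Keywords: } data-complexity, query answering, finite models,
nominals, counting quantifiers.
\end{abstract}

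\section{Introduction}
\label{sec:intro}
Suppose that a database $\Delta$ of ground literals is accompanied by a
background theory $\varphi$. A query $\psi$ is answered positively if
it holds in every model of $\Delta \cup \{\varphi\}$ or, in the finite
version of the problem, in every finite model. The cost of finding the
answer can be measured in two ways. The {\em data-complexity} treats
$\varphi$ and $\psi$ as fixed; the {\em combined complexity} counts
them as part of the input.

Pratt-Hartmann~\cite{ph09} proved that both versions of the problem
have co-NP-complete data-complexity when $\psi$ is a positive
conjunctive query and $\varphi$ belongs to $\cGC^2$, the guarded
two-variable fragment with counting. He also showed that both are
undecidable for the unguarded fragment $\cC^2$. The decidability result
requires that $\varphi$ mention no individual constants and place no
upper bound on the number of elements with a given property. Its proof
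depends on this restriction, because it begins by taking many disjoint
copies of a model.

Lifting the restriction yields a logic which we call $\GCp$. It
combines the features known in description logic as nominals, inverse
roles and counting. Query-answering is well understood when one of the
three is absent: see, for example, Glimm {\em et al.}~\cite{ghls08},
Ortiz {\em et al.}~\cite{oce08} and, for finite models, Gogacz {\em et
al.}~\cite{gim18}. Much less is known when all are present. Rudolph and
Glimm~\cite{rg10} proved that query-answering over arbitrary models is
decidable for the description logic $\mathcal{ALCHOIQ}b$. Their
algorithm interleaves two semi-decision procedures, and gives no bound
on either measure of complexity. Glimm, Kazakov and Lutz~\cite{gkl11}
showed that the combined problem is co-N2EXPTIME-hard for the sublogic
$\ALCOIF$. The data-complexity results of Lukumbuzya {\em et
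al.}~\cite{los24} concern atomic queries, and queries whose quantifiers
are guarded by closed predicates. For finite models, even decidability
has, to our knowledge, remained open. If transitive predicates are
added, as in $\SHOIF$, finite query-answering is undecidable
(Rudolph~\cite{rudolph16}); the corresponding question for arbitrary
models, which arises for the ontology language OWL~DL, was left open
in~\cite{ghls08,rg10}.

In this paper, we settle these questions. We show that the co-NP bounds
of~\cite{ph09} hold for the whole of $\GCp$, and for unions of
conjunctive queries, over both arbitrary and finite models. We show
that the combined complexity of both problems is Ackermann-complete,
and so not primitive recursive; the lower bound needs only $\ALCOIF$,
a single constant in the theory, and a single conjunctive query.
Finally, we exhibit a fixed $\SHOIF$-theory and a fixed conjunctive
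query for which query-answering over arbitrary models is undecidable.

Our upper bounds draw on three earlier ideas: the analysis of models by
messages and linear equations~\cite{ph05,ph09}; the strategy of
replacing parts of an unravelled model until only finitely many
elements behave like constants~\cite{rg10}; and coloured
blocking~\cite{gim18}. Rudolph and Glimm obtain their replacement parts
as infinite limits. We obtain ours by counting, which gives explicit
bounds and works for finite models.

\section{Preliminaries}
\label{sec:prelim}
All predicates are unary or binary, equality is written $\approx$, and
there are no function-symbols. A {\em guard} is an atom $r(x,y)$ or
$r(y,x)$. Let $Q$ range over $\exists$, $\exists_{\leq C}$,
$\exists_{\geq C}$ and $\exists_{=C}$, with $C$ written in binary, and
let $u$ range over $\{x,y\}$. The fragment $\GCp$ is generated by the
following rules:
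\begin{enumerate}
\item atoms whose arguments are $x$, $y$ or individual constants are
formulas, as are Boolean combinations of formulas;
\item if $\chi$ is a formula and $\gamma$ a guard, then
$Qu(\gamma \wedge \chi)$ is a formula;
\item if $\chi$ is a formula with no free variable other than $u$, then
$Qu\,\chi$ is a formula.
\end{enumerate}
We treat $\forall$ as an abbreviation. Up to trivial equivalences,
$\cGC^2$ results from banning constants and allowing only $\exists$ in
Rule~3. Thus
\begin{equation*}
\exists_{\leq 3} x\, (\mathrm{flight}(x,\mathrm{oslo}) \wedge
\exists_{\geq 50} y\, (\mathrm{flight}(y,x) \wedge \mathrm{capital}(y)))
\end{equation*}
is in $\GCp$, but fails to be in $\cGC^2$ on both counts. Theories of
$\mathcal{ALCHOIQ}b$ translate into $\GCp$ in the standard way, with
new predicates serving as guards for role expressions.

Our lower bounds concern two description logics. A {\em concept} is a
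formula in one free variable built from the atoms $p(x)$ and
$x \approx c$ using Boolean connectives and quantifications
$\exists y(\gamma \wedge \chi(y))$, where $\gamma$ is an equality-free
guard and $\chi$ a concept. An {\em $\ALCOIF$-sentence} is a
conjunction of sentences $\forall x \chi$, with $\chi$ a concept, and
of statements that certain binary predicates, or their converses, are
functional. Such sentences are expressible in $\GCp$. A {\em
$\SHOIF$-sentence} may also state inclusions between binary predicates
or their converses, and may declare predicates transitive, provided
that no relation declared functional includes one declared transitive.

A {\em positive conjunctive query} is an existentially quantified
conjunction of atoms without equality or constants. A {\em union query}
$\psi(\bar{y})$ is a finite disjunction of these, with free variables
among $\bar{y}$. Union queries are preserved by homomorphisms.

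\begin{definition}
Let $\varphi$ be a sentence and $\psi(\bar{y})$ a union query. An
instance of the problem $\cQ_{\varphi,\psi}$ consists of a finite set
$\Delta$ of ground literals and a tuple $\bar{a}$ of constants. It is
positive if every model of $\Delta \cup \{\varphi\}$ satisfies
$\psi(\bar{a})$. The problem $\cFQ_{\varphi,\psi}$ is defined in the
same way, using finite models. In the {\em combined} versions of these
problems, $\varphi$ and $\psi$ belong to the instance.
\end{definition}

Define functions on $\N$ by
\begin{equation*}
F_0(t) = t+1, \qquad F_{r+1}(t) = F_r^{t+1}(t), \qquad
F_\omega(t) = F_{t+1}(t),
\end{equation*}
where superscripts denote iteration. The class ACK consists of the
problems decidable in time $F_\omega(g(n))$ for some primitive
recursive $g$. {\em Ackermann-completeness} means completeness for ACK
under primitive recursive many-one reductions. The class is unchanged
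if we allow non-determinism, or apply an elementary function to the
time bound; and no Ackermann-hard problem is primitive recursive
(Schmitz~\cite{schmitz16}).

Our results are as follows. For every $\GCp$-sentence $\varphi$ and
union query $\psi$, the problems $\cQ_{\varphi,\psi}$ and
$\cFQ_{\varphi,\psi}$ are in co-NP (Theorem~\ref{theo:data}). This is
optimal, as both can be co-NP-hard with $\varphi$ in
$\cGC^2$~\cite[Theorem~2]{ph09}. The two combined problems are in ACK
(Theorem~\ref{theo:upper}), and are Ackermann-hard
(Theorem~\ref{theo:lower}). For some $\SHOIF$-sentence $\varphi$ and
positive conjunctive query $\psi$, the problem $\cQ_{\varphi,\psi}$ is
r.e.-complete (Theorem~\ref{theo:undec}).

Throughout, structures are finite or countably infinite, as the
L\"owenheim-Skolem Theorem permits, and substructures are induced. We
write $\N^* = \N \cup \{\aleph_0\}$, with cardinal addition.

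\section{The fragment $\GCp$}
\label{sec:fragment}
The aim of this section is to convert a model which falsifies a query
into a structure of bounded size which still falsifies it. There are
three stages. We first find a bounded set $N$ of elements such that
every element outside $N$ has very many possible substitutes. We then
use these substitutes to unfold the model, so that elements outside $N$
and the database have bounded degree. Lastly, we take a finite quotient
of the unfolded model.

We write $\tp[a]$ for the {\em 1-type} of $a$, the set of equality-free
literals in $x$ which it satisfies. For $a \neq b$, the {\em 2-type}
$\tp[a,b]$ is defined likewise, using $x$ and $y$. Distinct elements
are {\em adjacent} if some binary predicate relates them, in either
order. When we build a structure by assigning types, pairs to which no
type is assigned are non-adjacent. The following terminology is adapted
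from~\cite{ph09}.

\begin{definition}
Let $\Sigma$ be a finite, constant-free signature with distinguished
binary predicates $f_1, \ldots, f_m$. A $\Sigma$-structure is {\em
tidy} if each $f_i$ is a partial function and, for every $a$, those of
$a, f_1(a), \ldots, f_m(a)$ which are defined are distinct. We say that
$a$ sends its $i$th {\em message} to $f_i(a)$. The message is {\em
invertible} if $f_j(f_i(a)) = a$ for some (necessarily unique) $j$,
which we call its {\em return index}. The {\em star-type} of $a$ is
\begin{equation*}
\st[a] = (\tp[a], \tp[a,f_1(a)], \ldots, \tp[a,f_m(a)]),
\end{equation*}
where some entries may be undefined. By a star-type we always mean a
tuple arising in this way in a tidy structure.
\end{definition}
\noindent
The 2-type of a message shows whether it is invertible and, if so,
gives its return index.

\begin{definition}
A {\em specification} $\Phi$ consists of such a signature, a set of
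{\em permitted} star-types, a set of {\em permitted} 2-types, and
finitely many {\em cardinality conditions} $\exists_{\geq C} x \chi(x)$
or $\exists_{\leq C} x \chi(x)$, with $\chi$ quantifier-free. A {\em
model} of $\Phi$ is a tidy structure satisfying the cardinality
conditions, in which all elements have permitted star-types and all
adjacent pairs have permitted 2-types.
\end{definition}

\begin{lemma}
\label{lma:normal}
Given a constant-free $\GCp$-sentence $\varphi$ over a finite signature
$\Sigma_0$, we can compute in elementary time a finite set of
specifications, the $\Sigma_0$-reducts of whose models are exactly the
models of $\varphi$.
\end{lemma}
\begin{proof}
Express all quantifiers by means of $\exists_{\geq C}$ with $C \geq 1$,
and eliminate them from the inside out, transposing variables where
necessary. Replace an innermost subformula
$\exists_{\geq C} y(\gamma \wedge \chi)$ by $p(x)$, with $p$ new, and
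record the definition
\begin{equation}
\label{eq:def}
\forall x (p(x) \leftrightarrow \exists_{\geq C} y (\gamma \wedge \chi)).
\end{equation}
At an innermost subformula $\exists_{\geq C} x \chi(x)$ formed by
Rule~3, branch: either replace it by $\top$ and record it as a
cardinality condition, or replace it by $\bot$ and record
$\exists_{\leq C-1} x \chi(x)$. Keep the branches on which $\varphi$
evaluates to $\top$.

Each such branch gives a specification. Let $m \geq 1$ be at least the
sum of the numbers $C$ in its definitions, and add new predicates
$f_1, \ldots, f_m$. Permit a star-type if, for each
definition~\eqref{eq:def}, it makes $p(x)$ true exactly when it makes
$\gamma \wedge \chi$ true for at least $C$ of the values
$y = x, f_1(x), \ldots, f_m(x)$. Permit a 2-type unless it entails
$\neg p(x) \wedge \gamma \wedge \chi$ for some definition while
containing no atom $f_i(x,y)$.

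In a model of this specification, an element satisfying $p$ has at
least $C$ witnesses $y$. If $a$ does not satisfy $p$, then, since
$\gamma$ is a guard, its witnesses are all among
$a, f_1(a), \ldots, f_m(a)$, and so number fewer than $C$. Hence the
definitions hold, and with them $\varphi$. Conversely, given a model of
$\varphi$, follow the branch which is true in it, and interpret each
$p$ by its definition. For each element $a$ and each definition, select
$C$ witnesses, or all of them if there are fewer. List the selected
elements other than $a$, without repetition, as
$f_1(a), f_2(a), \ldots$.
\end{proof}

The next lemma says that the large entries of a solution to a
homogeneous system can be separated from the entries equal to 1.

\begin{lemma}
\label{lma:linear}
Let $\bar{v}$ be a solution over $\N^*$ of a system of equations of the
form $\sum_{i \in I} x_i = \sum_{i \in J} x_i$ in $\sigma$ unknowns.
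There is a solution $\bar{u}$ over $\N^*$ such that $u_i = 0$ whenever
$v_i \leq 1$, and $u_i > 0$ whenever $v_i > \sigma \cdot \sigma!$. If
all entries of $\bar{v}$ are finite, so are those of $\bar{u}$.
\end{lemma}
\begin{proof}
Suppose first that $\bar{v}$ is finite. The non-negative real solutions
form a pointed cone. By Carath\'eodory's Theorem, $\bar{v}$ is a
non-negative combination of generators of at most $\sigma$ extreme
rays. The coefficients of the system lie in $\{-1,0,1\}$, so, by
Cramer's rule, we may take the generators to be integer vectors with
entries at most $\sigma!$. Let $\bar{u}$ be the sum of those generators
whose coefficient in this combination exceeds 1. If $u_i > 0$, then
$v_i > 1$. If $u_i = 0$, then $v_i \leq \sigma \cdot \sigma!$.

In general, an equation involves unknowns with infinite values either
on both sides or on neither. Leave those values unchanged, and apply
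the finite case to the other unknowns and the equations of the second
kind.
\end{proof}

For the rest of this section, fix a specification $\Phi$, a model $\fA$
of $\Phi$, and an integer $k \geq 2$, which will bound the number of
variables in a query. Colour $A$ greedily with $(m+1)^k$ colours, so
that distinct elements linked by a chain of at most $k$ invertible
messages have different colours. For a word $w = i_1 \cdots i_l$ over
$\{1, \ldots, m\}$, write $a \cdot w$ for
$f_{i_l}(\cdots f_{i_1}(a) \cdots)$, evaluated in $\fA$.

\begin{definition}
A {\em pattern} is a partial function on the words of length at most
$k$, each of whose values consists of a star-type, a colour, and either
an element of $A$ (a {\em name}) or a {\em blank}. We write
$P \sqsubseteq P'$ if $P$ results from $P'$ by replacing zero or more
occurrences of names with blanks. For finite $N \subseteq A$ and
$r \leq k$, the pattern $\pat^N_r(a)$ is defined on those words $w$ of
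length at most $r$ for which $a \cdot w$ exists. It assigns to $w$ the
star-type and colour of $a \cdot w$, together with the name $a \cdot w$
if this element is in $N$, and a blank otherwise.
\end{definition}

\begin{definition}
Let $\sigma(N)$ be the number of distinct patterns $\pat^N_k(a)$ for
$a \in A$. A pattern is {\em $N$-abundant} if it equals $\pat^N_k(a)$
for more than $\sigma(N) \cdot \sigma(N)!$ elements $a$. The finite set
$N$ is {\em stable} if:
\begin{enumerate}
\item for each cardinality condition $\exists_{\leq C} x \chi$ of
$\Phi$, it contains all elements satisfying $\chi$; and
\item for each $a \in A \setminus N$, there is an $N$-abundant
$P \sqsubseteq \pat^N_k(a)$.
\end{enumerate}
\end{definition}
\noindent
We do not ask that $\pat^N_k(a)$ itself be abundant. On a long chain of
invertible messages, naming one element makes the pattern of the next
unique, and so that demand could force us to name the whole chain. The
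weaker demand suffices because a substitute with fewer names creates no
new matches for a query.

\begin{lemma}
\label{lma:stable}
There is a stable set of size at most $K(\Phi,k) = F_\omega(e)$, where
$e$ is an elementary function of $k$ and the size of $\Phi$, and does
not depend on $\fA$.
\end{lemma}
\begin{proof}
We maintain a finite set $N$ and a finite set $\cP$ of patterns, with
the invariant that each $a \in A \setminus N$ has some $P \in \cP$ with
$P \sqsubseteq \pat^N_k(a)$. Initially, $N$ consists of the elements
required by Condition~1, and
$\cP = \{\pat^\emptyset_k(a) \mid a \in A\}$. As long as some
$P \in \cP$ is not $N$-abundant, perform the following step. Replace
$P$ by all the patterns obtained from it by filling one blank with an
element of $N$; then add to $N$ all $a$ such that $\pat^N_k(a) = P$.

The invariant is preserved. Indeed, if $P \sqsubseteq \pat^N_k(a)$ and
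$a$ is not added, then $\pat^N_k(a)$ has a name where $P$ has a blank,
so one of the replacements serves for $a$. Enlarging $N$ only adds
names to the pattern of $a$. If the process halts, therefore, $N$ is
stable.

Let $\ell$ be the number of words of length at most $k$. Let
$x_0 \geq 2$ be an elementary bound on both $\ell$ and the number of
patterns without names, and call $x = |N| + |\cP| + x_0$ the {\em size}
of the current state. Then $\sigma(N) \leq x^{x+1}$, and one step
increases the size by at most $x^2 + \sigma(N) \cdot \sigma(N)!$. Thus
the new size is at most $F_c(x)$, for an absolute constant $c$.

We show by induction on $j$ that any run of consecutive steps, each
removing a pattern with fewer than $j$ blanks, is finite, and leads
from size at most $x$ to size at most $F_{c+2j}(x)$. For $j = 0$, the
run is empty. In a run for $j+1$, no pattern with $j$ blanks is
created, so at most $x$ steps remove one. These steps divide the run
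into at most $x+1$ runs for $j$. Hence it is finite, and the final size
is at most
\begin{equation*}
F_{c+2j}^{2x+1}(x) \leq F_{c+2j+1}^{2}(x) \leq F_{c+2j+2}(x).
\end{equation*}
The whole process is a run for $j = \ell+1$, and its initial size is
elementary. The bound follows.
\end{proof}

Fix a stable set $N$, and omit it from the notation. We next assemble a
supply of substitutes which is closed under invertible messages and
contains no copy of an element of $N$. Unlike $\fA$ itself, this supply
can be duplicated at will.

\begin{lemma}
\label{lma:supply}
There are a countable set $S$, finite if $A$ is finite, a map
$b \mapsto b^\circ$ from $S$ to $A \setminus N$, and partial functions
$g_1, \ldots, g_m$ on $S$, such that:
\begin{enumerate}
\item every abundant pattern is $\pat_k(b^\circ)$ for some $b \in S$;
\item $g_i(b)$ is defined just in case $b^\circ$ has an invertible
$i$th message; if that message has return index $j$, then
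$g_j(g_i(b)) = b$ and
$\pat_{k-1}(g_i(b)^\circ) = \pat_{k-1}(b^\circ \cdot i)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Say that $a \in A$ has {\em label} $(i,R,j,R')$ if its $i$th message is
invertible with return index $j$, $\pat_{k-1}(a) = R$ and
$\pat_{k-1}(a \cdot i) = R'$. The colouring ensures that $R \neq R'$.
The labels of $a$ are determined by $\pat_k(a)$. Moreover, $f_i$ maps
the elements with label $(i,R,j,R')$ bijectively to those with the
reverse label $(j,R',i,R)$.

For each of the $\sigma(N)$ patterns $P$ of the form $\pat_k(a)$, let
$v_P$ be the number of elements having that pattern. The bijections
just described give equations for the $v_P$ as in
Lemma~\ref{lma:linear}; let $\bar{u}$ be the solution provided by that
lemma. For each $P$, put $u_P$ new elements $b$ into $S$, and choose
$b^\circ$ with $\pat_k(b^\circ) = P$. The pattern of an element of $N$
has $v_P = 1$, so $b^\circ \notin N$; and abundant patterns have
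$u_P > 0$. Give $b$ the labels of $b^\circ$. Since $\bar{u}$ is a
solution, each label occurs in $S$ as often as its reverse. Mutually
inverse bijections between the corresponding sets define the $g_i$.
\end{proof}

We can now prove the key lemma of this section.

\begin{lemma}
\label{lma:unfold}
Let $D \subseteq A$ be finite. There is a model $\fB$ of $\Phi$, whose
domain is partitioned into {\em blocks}, such that:
\begin{enumerate}
\item $A$ is a block, its elements keep their 1-types, and
$\fB|_D = \fA|_D$;
\item invertible messages stay within blocks, and all blocks are finite
if $A$ is;
\item each element outside $N \cup D$ is adjacent to at most $m+1$
elements;
\item each substructure of $\fB$ with at most $k$ elements has a
homomorphism to $\fA$.
\end{enumerate}
\end{lemma}
\begin{proof}
The blocks will form a tree with root $A$, all other blocks being
copies of $S$. Each element $b$ has an {\em origin} $b^\circ \in A$,
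given by Lemma~\ref{lma:supply}, or by $b^\circ = b$ if $b \in A$. It
receives the 1-type and colour of $b^\circ$. Whenever $b^\circ \cdot i$
exists, we shall choose a target $b * i$, and set
$\tp^\fB[b, b*i] = \tp^\fA[b^\circ, b^\circ \cdot i]$.

In the root block, retain the 2-types of all pairs in $D$, of all
invertible messages, and of all messages sent to $N$. Messages retained
in this way keep their targets. In any other block, put $b * i = g_i(b)$
whenever the latter is defined. The messages still lacking targets are
non-invertible. We treat them as follows, working down the tree level
by level.
\begin{itemize}
\item If $b^\circ \cdot i \in N$, put $b * i = b^\circ \cdot i$.
\item Otherwise, attach a new copy of $S$ as a child of the block of
$b$. By stability and Lemma~\ref{lma:supply}, it contains an element
$c$ with $\pat_k(c^\circ) \sqsubseteq \pat_k(b^\circ \cdot i)$. Put
$b * i = c$, and call this message a {\em bridge}.
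\end{itemize}
In every case,
\begin{equation}
\label{eq:step}
\pat_{k-1}((b*i)^\circ) \sqsubseteq \pat_{k-1}(b^\circ \cdot i).
\end{equation}

We check that these assignments do not clash. By~\eqref{eq:step}, they
respect 1-types, and the two ends of an invertible message prescribe
converse 2-types. The elements $b, g_1(b), \ldots, g_m(b)$ are distinct
because their colours are, and the messages from $b$ to $N$ have
distinct targets because $\fA$ is tidy. The only remaining danger is a
bridge $b * i = c$ with $b \in N$ and $c * j = b$. But then $b$ is
named at position $j$ in $\pat_k(c^\circ)$, and hence in
$\pat_k(b \cdot i)$. So $b \cdot ij = b$, whereas the $i$th message of
$b$ is non-invertible.

Thus $\fB$ is tidy, each element has the star-type of its origin, and
the 2-types of adjacent pairs all occur in $\fA$. The cardinality
conditions hold because the root block is $A$ and all other elements
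have origins outside $N$. Hence $\fB$ is a model of $\Phi$ with
Properties~1 and~2. An element outside $N \cup D$ is adjacent only to
its own targets and to the source of at most one bridge. This gives
Property~3.

Extend the notation $b * i$ to words. By~\eqref{eq:step} and induction
on the length $l \leq k$ of $w$, the element $b * w$ exists just in
case $b^\circ \cdot w$ does, and then
$\pat_{k-l}((b*w)^\circ) \sqsubseteq \pat_{k-l}(b^\circ \cdot w)$. In
particular:
\begin{equation}
\label{eq:words}
\begin{minipage}{0.8\textwidth}
$b * w$ and $b^\circ \cdot w$ have the same star-type and colour, and
are equal if $b * w \in N$.
\end{minipage}
\end{equation}

For Property~4, let $X \subseteq B$ with $|X| \leq k$. Define $h$ to be
the identity on $X \cap A$; this is a homomorphism on that set. Now let
$Y$ be a connected component of $X \setminus A$ under adjacency. Blocks
other than $A$ are linked to one another only by bridges, so there is a
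unique highest block meeting $Y$. Take a spanning tree of $Y$. If the
bridge into that highest block runs from $X \cap A$ to $Y$, add it to
the spanning tree, and let the root $y_0$ be its source. Otherwise, let
$y_0$ be any element of $Y$ in that block.

Every bridge within $Y$ disconnects $Y$, so it belongs to the spanning
tree, where it points away from $y_0$. All other edges within $Y$ are
invertible messages. Hence the path in the spanning tree from $y_0$ to
any $y$ spells a word $w_y$ of length less than $k$ with
$y = y_0 * w_y$. Put $h(y) = y_0^\circ \cdot w_y$. This agrees with the
earlier definition if $y_0 \in A$, and preserves star-types
by~\eqref{eq:words}.

It remains to show that $h(y') = h(y) \cdot i$ for each message
$y' = y * i$ within $X$ which has an end in $Y$; the 2-type of that
message is then preserved. For edges of the spanning tree, this holds
by definition. For a message from $Y$ to $N$, it follows
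from~\eqref{eq:words}, applied to $y_0$ and the word $w_y i$. In the
remaining case, $y$ and $y'$ lie in one block, and the message is
invertible. The path between them in the spanning tree cannot cross a
bridge, since it could not return. Its image is therefore a chain of at
most $k-1$ invertible messages between $h(y')$ and $h(y)$, and one more
such message leads to $h(y) \cdot i$. By~\eqref{eq:words}, both $h(y')$
and $h(y) \cdot i$ have the colour of $y'$. By the choice of colouring,
they are equal.
\end{proof}

The structure $\fB$ may be infinite even when $\fA$ is finite. What
matters is that its blocks are then finite. Our last task is to form a
finite quotient. The following lemma is a version of the coloured
blocking principle of Gogacz {\em et al.}~\cite{gim18}; for graphs of
bounded degree, the idea goes back to H\"aggkvist and Hell~\cite{hh93}.
We include a proof because we need the dependence on $|U|$ to be
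polynomial.

\begin{lemma}
\label{lma:quotient}
Let $\fB$ be a $\Sigma$-structure and $U \subseteq B$ a finite set,
such that each element outside $U$ is adjacent to at most $m+1$
elements. There are a structure $\fT$ and a surjection
$\eta: B \rightarrow T$ such that:
\begin{enumerate}
\item $|T| \leq (|U|+2)^{e'}$, where $e'$ is elementary in $|\Sigma|$
and $k$;
\item $\eta$ preserves 1-types, $U \subseteq T$, and
$\eta^{-1}(u) = \{u\}$ for all $u \in U$;
\item $\eta$ maps adjacent pairs to adjacent pairs of the same 2-type,
and every adjacent pair of $\fT$ is obtained in this way;
\item each substructure of $\fT$ with at most $k$ elements has a
homomorphism to $\fB$.
\end{enumerate}
\end{lemma}
\begin{proof}
Choose a colouring $\lambda$ of $B \setminus U$ with $(m+2)^k$ colours
which separates distinct elements joined by a path of length at most
$k$ within $B \setminus U$. Put $\view_r(u) = u$ for $u \in U$ and all
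$r$. For $b \notin U$, put $\view_0(b) = (\lambda(b), \tp[b])$ and
\begin{equation*}
\view_{r+1}(b) = \big(\view_0(b),\
\{ (\tp[b,b'], \view_r(b')) \mid b' \text{ is adjacent to } b \} \big).
\end{equation*}
Note that $\view_{r+1}(b)$ determines $\view_r(b)$. Let
$\eta = \view_k$, and let $T$ be its range. A view is a tree with at
most $(m+2)^k$ nodes, labelled by types, colours and elements of $U$;
this gives Property~1. An element $b \notin U$ and its neighbours have
pairwise distinct values of $\view_0$. Hence adjacent elements have
distinct images, and these images determine their 2-type. We may
therefore use Properties~2 and~3 to define $\fT$.

For Property~4, let $X \subseteq T$ with $|X| \leq k$, and let $h$ be
the identity on $X \cap U$. In each component $Y$ of $X \setminus U$,
fix a rooted spanning tree. We choose $h$ so that, if $t$ has depth
$j$, then $h(t)$ has the same $\view_{k-j}$ as the elements of
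$\eta^{-1}(t)$. Map the root to any of its pre-images. Suppose $h(t)$
has been chosen, where $t$ has depth $j < k$, and let $t' \in X$ be
adjacent to $t$. By Property~3 and the definition of views, $h(t)$ has
a neighbour $b$ such that $\tp^\fB[h(t),b] = \tp^\fT[t,t']$, and $b$
has the same $\view_{k-j-1}$ as the elements of $\eta^{-1}(t')$. If
$t'$ is a child of $t$, put $h(t') = b$. This defines $h$ on $Y$.

In the other cases too, $b = h(t')$. This is immediate if $t' \in U$.
If $t' \in Y$, then $b$ and $h(t')$ have the same $\lambda$-colour, and
are joined within $B \setminus U$ by the edge from $b$ to $h(t)$
followed by the image of a path of length at most $k-1$ in the spanning
tree. So $h$ is a homomorphism.
\end{proof}

\section{Data-complexity of query-answering and finite
query-answering for $\GCp$}
\label{sec:data}
The quotient constructed above need not be a model of $\Phi$. In this
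section, we equip it with multiplicities from which a model can be
recovered. The result is a certificate, of polynomial size in the data,
that the query is not entailed.

Let $\Phi$ be a specification over $\Sigma$, let $\fD$ be a finite
$\Sigma$-structure, and let $\psi$ be a union query over $\Sigma$
without free variables, each disjunct of which has at most $k$
variables ($k \geq 2$). A {\em counter-model} is a model of $\Phi$
which has $\fD$ as a substructure and falsifies $\psi$.

\begin{definition}
Let $\fT$ be a finite $\Sigma$-structure, not necessarily tidy. A {\em
fan} with {\em centre} $t \in T$ is a tuple $(t,t_1,\ldots,t_m)$, with
each $t_i$ either undefined or in $T \setminus \{t\}$, such that
$(\tp[t], \tp[t,t_1], \ldots, \tp[t,t_m])$ is a permitted star-type.
Suppose that each fan is given a {\em weight} in $\N^*$. Write $W(t)$
for the total weight of the fans with centre $t$, and $W_i(t,t')$ for
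the total weight of those among them with $t_i = t'$. We call $\fT$,
with these weights, a {\em certificate} if:
\begin{description}
\item[(C1)] $\fT$ has $\fD$ as a substructure and falsifies $\psi$, and
its adjacent pairs have permitted 2-types;
\item[(C2)] $W(t) \geq 1$ for all $t \in T$; $W(t) = 1$ for all
$t \in D$; and $W_i(t,t') = 1$ whenever $\fD \models f_i[t,t']$;
\item[(C3)] $W_i(t,t') = W_j(t',t)$ whenever $\fT \models f_i[t,t']$
and $\fT \models f_j[t',t]$;
\item[(C4)] the cardinality conditions of $\Phi$ hold when each
$t \in T$ is counted $W(t)$ times.
\end{description}
\end{definition}

\begin{lemma}
\label{lma:complete}
If there is a counter-model, then there is a certificate with
$|T| \leq (|D| + K(\Phi,k) + 2)^{e'}$. If the counter-model is finite,
the weights can be chosen finite.
\end{lemma}
\begin{proof}
Let $\fA$ be a counter-model. Take $N$ from Lemma~\ref{lma:stable},
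$\fB$ from Lemma~\ref{lma:unfold}, and $\fT$ and $\eta$ from
Lemma~\ref{lma:quotient} with $U = N \cup D$. A match for $\psi$ in
$\fT$ would transfer to $\fB$, and from there to $\fA$. So (C1) holds.

Let $B'$ be a union of finitely many blocks, including $A$, such that
$\eta(B') = T$. If $A$ is finite, so is $B'$. Each $b \in B'$
determines the fan $(\eta(b), \eta(b*1), \ldots, \eta(b*m))$. Let the
weight of a fan be the number of $b \in B'$ which determine it. Then
(C2) is immediate, and (C4) holds because $A \subseteq B' \subseteq B$.
In the situation of (C3), the messages being counted are invertible,
and so stay within $B'$. Hence $b \mapsto b * i$ is a bijection between
the sets counted by the two sides.
\end{proof}

\begin{lemma}
\label{lma:sound}
If there is a certificate, then there is a counter-model. If the
weights are finite, the counter-model can be chosen finite.
\end{lemma}
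\begin{proof}
Form a set $M$ by taking, for each fan, as many elements as its weight,
and let $\eta$ map each element to the centre of its fan. By (C2),
$\eta$ is onto, and we may identify each $t \in D$ with its only
pre-image. Let $a$ have the fan $(t,t_1,\ldots,t_m)$, with $t_i$
defined. We choose an $i$th {\em target} for $a$ in $\eta^{-1}(t_i)$.
If $\fT \models f_j[t_i,t]$ for some $j$, we use a fixed pair of
mutually inverse bijections between the sets counted by $W_i(t,t_i)$
and $W_j(t_i,t)$; these exist by (C3). Otherwise, we choose
arbitrarily.

Define $\fM$ by giving each $a$ the 1-type of $\eta(a)$, and giving
$(a,a')$ the 2-type of $(\eta(a),\eta(a'))$ whenever one of $a, a'$ is
a target of the other, or they are distinct elements of $D$. No clashes
are possible, as all types are read from $\fT$. Since $\eta$ is a
homomorphism, $\fM$ falsifies $\psi$. It has $\fD$ as a substructure,
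its adjacent pairs have permitted 2-types, and it satisfies the
cardinality conditions by (C4).

Suppose $\fM \models f_i[a,a']$. Then $a \neq a'$, since no star-type
contains $f_i(x,x)$. We claim that $a'$ is the $i$th target of $a$. If
$a'$ is some target of $a$, this holds because a 2-type occurring in a
star-type contains only one of the atoms $f_1(x,y), \ldots, f_m(x,y)$.
If $a$ is a target of $a'$, it holds by the choice of bijections. If
$a, a' \in D$, it holds by (C2). Hence $\fM$ is tidy, and every element
has the permitted star-type given by its fan.
\end{proof}

\begin{theorem}
\label{theo:data}
For every $\GCp$-sentence $\varphi$ and every union query
$\psi(\bar{y})$, the problems $\cQ_{\varphi,\psi}$ and
$\cFQ_{\varphi,\psi}$ are in {\rm co-NP}.
\end{theorem}
\begin{proof}
Given $\Delta$ and $\bar{a}$, we must test
$\Delta \cup \{\varphi, \neg\psi(\bar{a})\}$ for (finite)
satisfiability. We may assume that $\Delta$ mentions some constant and,
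by renaming, that it uses none of the new predicates introduced below.

For each constant $c$ of $\varphi$, take a new predicate $p_c$, conjoin
$\exists_{=1} x\, p_c(x)$ to $\varphi$, and add $p_c(c)$ to $\Delta$.
Then eliminate $c$ from $\varphi$, replacing $r(x,c)$ by
$\exists y (r(x,y) \wedge p_c(y))$, $p(c)$ by
$\exists x(p(x) \wedge p_c(x))$, and so on. For each free variable
$y_i$ of $\psi$, take a new predicate $q_i$, add $q_i(a_i)$ to
$\Delta$, and, in every disjunct, conjoin $q_i(y_i)$ and quantify $y_i$
existentially. Since $q_i$ can be interpreted as a singleton, this does
not affect (finite) satisfiability. Now $\varphi$ is constant-free,
$\psi$ has no free variables, and both are still independent of the
instance. Proceed as follows.
\begin{enumerate}
\item Guess one of the specifications $\Phi$ of Lemma~\ref{lma:normal},
where $\Sigma_0$ consists of the predicates of $\varphi$ and $\psi$.
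Let $\Sigma$ be its signature.
\item Guess a $\Sigma$-structure $\fD$ and a map from the constants of
$\Delta$ onto $D$. Check that the literals of $\Delta$ involving
$\Sigma$ or $\approx$ are true under this map, and that it makes no two
of the other literals contradictory.
\item Guess a structure $\fT$ within the size bound of
Lemma~\ref{lma:complete}, and check (C1).
\item Guess which fans have weight $\aleph_0$; for the finite problem,
none may. Guess the remaining weights, and check (C2)--(C4).
\end{enumerate}
By Lemmas~\ref{lma:normal}, \ref{lma:complete} and~\ref{lma:sound},
some run succeeds just in case $\Delta \cup \{\varphi,\neg\psi\}$ is
(finitely) satisfiable.

As $\varphi$ and $\psi$ are fixed, the numbers $m$, $k$, $e'$ and
$K(\Phi,k)$ are bounded by constants. Hence $|T|$ is polynomial in the
size of the instance. So are the number $|T|^k$ of assignments to be
tried for each disjunct of $\psi$, and the number of fans, which is at
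most $(|T|+1)^{m+1}$. Once the infinite weights are fixed, (C2)--(C4)
amount to a system of linear inequalities over $\N$ of polynomial size.
If such a system is solvable, it has a solution of polynomial length in
binary (Papadimitriou~\cite{papadimitriou81}). The procedure therefore
runs in non-deterministic polynomial time.
\end{proof}

\begin{theorem}
\label{theo:upper}
The combined query-answering and finite query-answering problems for
$\GCp$-sentences and union queries are in {\rm ACK}.
\end{theorem}
\begin{proof}
The above procedure is uniform in $\varphi$ and $\psi$. On inputs of
size $n$, its running time is elementary in $n + K(\Phi,k)$. By
Lemmas~\ref{lma:normal} and~\ref{lma:stable},
$K(\Phi,k) \leq F_\omega(g(n))$ for an elementary function $g$.
\end{proof}

\section{Combined complexity of query-answering and finite
query-answering}
\label{sec:lower}
The only non-elementary quantity in our algorithm is the bound of
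Lemma~\ref{lma:stable}. In this section, we show that growth of this
order is unavoidable. The idea is as follows. The negation of a query
cannot directly require two elements to be equal. Suppose, however,
that a positive formula $\NE(w,z)$ is known to hold for every candidate
$w$ other than $z$. Then forbidding $\NE(w,z)$ forces $w = z$. We use
such forced equalities to build a chain $z_0, z_1, \ldots$, each new
element of which extends the range of the formula $\NE$.

It is convenient to work with union queries. A familiar device, using
one element which satisfies every query, removes the disjunctions
afterwards. Call a conjunctive query {\em connected} if its binary
atoms link its variables into a connected graph.

\begin{lemma}
\label{lma:union}
Let $\varphi$ be an $\ALCOIF$- or $\SHOIF$-sentence whose only constant
is $o$, and let $\psi$ be a union query with connected disjuncts and no
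free variables. We can compute a sentence $\varphi'$ of the same kind
and a positive conjunctive query $\psi'$, and, from any $\Delta$ over
the predicates of $\varphi$ and $\psi$, a set $\Delta'$, such that
$\Delta \cup \{\varphi,\neg\psi\}$ is $($finitely$)$ satisfiable just
in case $\Delta' \cup \{\varphi',\neg\psi'\}$ is. These computations
take polynomial time.
\end{lemma}
\begin{proof}
Write $\psi$ as $\bigvee_{i=1}^l \exists x_i \psi_i(x_i)$. Take a new
unary predicate $E$, new binary predicates $r_0, \ldots, r_l$ and a new
constant $b$. Let $\psi'$ be the prenex form of
\begin{equation*}
\exists y \exists x_1 \cdots \exists x_l
\bigwedge_{1 \leq i \leq l} (r_i(y,x_i) \wedge \psi_i(x_i)).
\end{equation*}
To obtain $\varphi'$, replace each conjunct $\forall x \chi$, with
$\chi$ a concept, by $\forall x(E(x) \rightarrow \chi)$, and add the
following $\ALCOIF$-statements: $o$ satisfies $E$; no old predicate
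links an element in $E$ to one outside; $r_0$ is functional; and, for
$1 \leq i \leq l$, every element of $E$ has an $r_i$-predecessor which,
for all $j \in \{1,\ldots,l\} \setminus \{i\}$, is $r_j$-related to an
$r_0$-successor of $o$. To obtain $\Delta'$, add $E(c)$ for each
constant $c$ of $\Delta$, the atom $r_0(o,b)$, and all atoms $p(b)$ and
$r(b,b)$ with old predicates.

In a model of $\Delta' \cup \{\varphi',\neg\psi'\}$, the substructure
on $E$ satisfies $\Delta \cup \{\varphi\}$. It falsifies $\psi$: since
$b$ satisfies every $\psi_j$, an element of $E$ satisfying some
$\psi_i$ would give a match for $\psi'$. Conversely, take a model of
$\Delta \cup \{\varphi,\neg\psi\}$, and let $E$ be its domain. Adjoin
$b$, with the atoms listed above. For each $a \in E$ and each $i$,
adjoin an element $y_{a,i}$ which is $r_i$-related to $a$, and
$r_j$-related to $b$ for the other $j \geq 1$. A match for $\psi'$
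would send $y$ to some $y_{a,i}$, and $x_i$ to $a$. By connectedness,
it would match $\psi_i$ inside $E$, which is impossible.
\end{proof}

A {\em tiling system} consists of a finite set $\Theta$ of tiles and
two relations $H, V \subseteq \Theta^2$. For $L \leq \infty$, an {\em
$L$-tiling} assigns tiles to the points $(i,j) \in \N^2$ with
$i+j \leq L$, so that horizontal neighbours are related by $H$ and
vertical neighbours by $V$. It {\em starts with} the row
$\theta_0, \ldots, \theta_l$ if it puts $\theta_i$ at $(i,0)$ for all
$i \leq l$. We use the standard encoding of computations by tilings
(see B\"orger {\em et al.}~\cite{bgg97}) in the following form. For
each deterministic Turing machine there are a tiling system, a constant
$c_1$, and a polynomial-time map taking each input $\xi$ to a row of
length at most $c_1(|\xi|+1)$, such that:
\begin{itemize}
\item if the machine does not halt on $\xi$, some $\infty$-tiling
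starts with that row;
\item if it halts within $r$ steps, and $L \geq c_1(r+|\xi|+1)$, no
$L$-tiling starts with that row.
\end{itemize}

We first describe the apparatus shared by this section and the next.
Functional predicates are written as partial functions. A {\em
prohibition} is a positive existential formula, possibly involving such
function terms and equations between them; an atom is understood to
assert that its terms are defined. A structure {\em obeys} the
prohibition if no assignment satisfies it. By un-nesting terms,
distributing disjunctions and identifying equated variables, we can
convert any finite set of prohibitions into a union query which is
false exactly when all are obeyed. For all the prohibitions below, the
resulting disjuncts are connected.

Fix a tiling system. We use a constant $o$; unary predicates
$\mathrm{num}$ and $\mathrm{cell}$, whose instances we call {\em
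numerals} and {\em cells}; unary predicates $\last$ and
$\theta \in \Theta$; and binary predicates $s$, $X$, $Y$ and $\nx$. The
following axioms are expressible in $\ALCOIF$.
\begin{description}
\item[(A1)] The predicates $s$, $X$ and $\nx$, and the converse of $s$,
are functional.
\item[(A2)] The element $o$ is a numeral with no $s$-predecessor. Every
other numeral is the $s$-successor of a numeral. Any $s$-successor of a
numeral is a numeral.
\item[(A3)] For each numeral $v$, there is a cell $c$ with $Y(c,v)$ and
$X(c) = o$.
\item[(A4)] Each cell carries a tile and has a numeral as its
$X$-value. Unless it satisfies $\last$, it has a cell as its
$\nx$-value.
\end{description}
Write $\at(c,u,v)$ for $X(c,u) \wedge Y(c,v) \wedge \mathrm{num}(v)$.
The {\em tiling prohibitions} are
\begin{align*}
&\theta(c) \wedge \at(c,u,v) \wedge \theta'(c') \wedge \at(c',u,v)
 && (\theta \neq \theta'),\\
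&\theta(c) \wedge \at(c,u,v) \wedge \theta'(c') \wedge \at(c',s(u),s(v))
 && ((\theta,\theta') \notin H),\\
&\theta(c) \wedge \at(c,u,v) \wedge \theta'(c') \wedge \at(c',u,s(v))
 && ((\theta,\theta') \notin V).
\end{align*}
For a row $\bar{\theta} = \theta_0, \ldots, \theta_l$, let
$\Delta_{\bar{\theta}}$ consist of the atoms $s(b_i,b_{i+1})$ for
$i < l$, and $X(e_i,b_i)$, $Y(e_i,b_i)$ and $\theta_i(e_i)$ for
$i \leq l$. Here $b_0$ is $o$, and the other constants are new.

In a model of (A1)--(A4), put $z_0 = o$ and $z_{t+1} = s(z_t)$, for as
long as these exist, and let $Z_t = \{z_0,\ldots,z_t\}$. The $z_t$ are
distinct numerals. Every numeral outside $Z_{t+1}$ is the successor of
a numeral outside $Z_t$. Call the model {\em complete up to} $t$ if
$z_t$ exists and, for all $p \leq q \leq t$, some cell $c$ satisfies
$\at(c,z_p,z_q)$. We regard such a cell as lying at the point
$(p,q-p)$.

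\begin{remark}
\label{remark:tiling}
Suppose that a model of $\Delta_{\bar{\theta}}$ and {\rm (A1)--(A4)}
obeys the tiling prohibitions, and is complete up to every finite
$t \leq L$, where $l \leq L \leq \infty$. Then its cells define an
$L$-tiling starting with $\bar{\theta}$. Conversely, such a tiling
yields such a model, which we call {\em standard}. Its numerals are the
natural numbers up to $L$, and its cells are the pairs $(p,q)$ of
numerals with $p \leq q$. The cell $(p,q)$ has $X$-value $p$, $Y$-value
$q$ and the tile at $(p,q-p)$. It satisfies $\last$ if $p = q$, and has
$\nx$-value $(p+1,q)$ otherwise.
\end{remark}

Our task is thus to enforce completeness up to a very large number. Fix
$d \geq 1$, and let $n = 2d+1$. We define a sequence of {\em addresses}
$\alpha_t = (\alpha_t(0), \ldots, \alpha_t(d)) \in \N^{d+1}$. Let
$\alpha_0 = (n,0,\ldots,0)$. If $\alpha_t$ is not the zero tuple,
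obtain $\alpha_{t+1}$ by subtracting 1 from its last non-zero
coordinate, and setting all later coordinates to $t$. The sequence is
strictly decreasing in the lexicographic order, and so reaches zero at
some time $L_d$. Such sequences are a classical source of Ackermannian
growth (see Figueira {\em et al.}~\cite{ffss11}).

\begin{lemma}
\label{lma:address}
We have $L_d \geq F_\omega(d)$. Moreover, if $1 \leq q \leq L_d$,
$1 \leq j \leq d$ and $p = \alpha_q(j)$, then $p < q$, and
$(\alpha_p(0),\ldots,\alpha_p(j-1))$ is lexicographically greater than
$(\alpha_q(0),\ldots,\alpha_q(j-1))$.
\end{lemma}
\begin{proof}
Let $r \leq d$, and suppose that $\alpha_t$ is non-zero but its last
$r$ coordinates vanish. We claim that they next all vanish at time
$F_r(t)$. This is trivial for $r = 0$. For $r+1$, the first step sets
coordinate $d-r$ to $t$, and it still has this value at time $F_r(t)$.
Each further application of $F_r$ lowers it by 1, so the required time
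is $F_r^{t+1}(t)$. This proves the claim. Hence
$L_d = F_d^{2d+1}(0) \geq F_d^{d+1}(d) = F_\omega(d)$.

For the second statement, let $t < q$ be greatest such that the step
from $\alpha_t$ lowers a coordinate with index less than $j$. (The step
from $\alpha_0$ does so.) That step sets coordinate $j$ to $t$. From
then until time $q$, coordinate $j$ does not increase, and the earlier
coordinates do not change. So $p \leq t$, and the statement follows.
\end{proof}

To store addresses in numerals, we use unary predicates
$\ph_0, \ldots, \ph_n$ for coordinate 0, and binary predicates
$a_1, \ldots, a_d$ for the others. Say that coordinate 0 of $v$ is zero
if $\ph_0(v)$ holds, and that coordinate $i \geq 1$ is zero if
$a_i(v) = o$. With further unary predicates $J_0, \ldots, J_d$, we add
these $\ALCOIF$-axioms.
\begin{description}
\item[(A5)] The predicates $Y, a_1, \ldots, a_d$ are functional. Each
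cell has a numeral as its $Y$-value. Each numeral satisfies exactly one
$\ph_p$, and has a numeral as its $a_i$-value for every $i$.
\item[(A6)] The predicate $\ph_n$ holds of $o$ alone, and $a_i(o) = o$
for every $i$.
\item[(A7)] The predicate $J_j$ holds of just those numerals $v$ whose
last non-zero coordinate is $j$. For such $v$, the successor $s(v)$
exists. If $v$ satisfies $\ph_p$, then $s(v)$ satisfies $\ph_{p-1}$
when $j = 0$, and $\ph_p$ when $j \geq 1$.
\end{description}
Write $u \prec v$ for $\exists c\, \at(c,s(u),v)$. For
$0 \leq j \leq d$, the following positive formulas compare addresses on
coordinates $0, \ldots, j$:
\begin{align*}
\EQ_j(u,v) &:= \Big(\bigvee_{p} (\ph_p(u) \wedge \ph_p(v))\Big) \wedge
   \bigwedge_{1 \leq i \leq j} a_i(u) \approx a_i(v),\\
\LT_j(u,v) &:= \bigvee_{p<q} (\ph_p(u) \wedge \ph_q(v)) \vee
   \bigvee_{1 \leq i \leq j} (\EQ_{i-1}(u,v) \wedge a_i(u) \prec a_i(v)),\\
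\LE_j(u,v) &:= \EQ_j(u,v) \vee \LT_j(u,v).
\end{align*}
Let $\NE(u,v)$ be $\LT_d(u,v) \vee \LT_d(v,u)$. We impose the
prohibitions
\begin{align*}
&\LE_{j-1}(a_j(s(v)), s(v)) && (1 \leq j \leq d) \tag{P1}\\
&\LE_d(v,s(v)) \tag{P2}\\
&J_j(v) \wedge \NE(a_i(s(v)), a_i(v)) && (1 \leq i < j \leq d) \tag{P3}\\
&J_j(v) \wedge s(u) \approx a_j(v) \wedge \NE(a_j(s(v)), u)
   && (1 \leq j \leq d) \tag{P4}\\
&J_j(v) \wedge \NE(a_i(s(v)), v) && (0 \leq j < i \leq d) \tag{P5}\\
&\last(c) \wedge \NE(X(c),Y(c)) \tag{P6}\\
&\NE(X(\nx(c)), s(X(c))) \tag{P7}\\
&\NE(Y(\nx(c)), Y(c)). \tag{P8}
\end{align*}

\begin{lemma}
\label{lma:force}
Every standard model with $L = L_d$ expands to a model of {\rm
(A1)--(A7)} obeying {\rm (P1)--(P8)}. Conversely, every model of {\rm
(A1)--(A7)} obeying {\rm (P1)--(P8)} is complete up to $L_d$.
\end{lemma}
\begin{proof}
In a standard model, store $\alpha_t$ in the numeral $t$, and interpret
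the $J_j$ as (A7) requires. On numerals, $u \prec v$ then means
$u < v$, $\LT_d(u,v)$ means $u > v$, and $\NE(u,v)$ means $u \neq v$.
Lemma~\ref{lma:address} shows that (P1) is obeyed, and the other
requirements are immediate.

For the converse, say that a numeral $w$ {\em begins with}
$(p_0,\ldots,p_i)$ if it satisfies $\ph_{p_0}$, and $a_h(w) = z_{p_h}$
for $1 \leq h \leq i$. Say that $w$ is {\em below} an address $\alpha$
{\em at} $i$ if it begins with $(\alpha(0),\ldots,\alpha(i-1),p)$ for
some $p < \alpha(i)$. We prove the following by induction on
$t \leq L_d$:
\begin{enumerate}
\item[(a)] for all $p \leq t$, $z_p$ exists and begins with $\alpha_p$;
\item[(b)] every numeral outside $Z_t$ is below $\alpha_t$ at some
index;
\item[(c)] $\NE(w,z_p)$ holds for all $p \leq t$ and all numerals
$w \neq z_p$;
\item[(d)] the model is complete up to $t$.
\end{enumerate}
For $t = 0$, these follow from (A3), (A5) and (A6). Assume them for
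$t < L_d$, and let $j$ be the index of the last non-zero coordinate of
$\alpha_t$. By (d), $z_p \prec z_q$ whenever $p < q \leq t$. This is
all we shall need to compare numerals with
$\alpha_0, \ldots, \alpha_{t+1}$, since coordinates $1, \ldots, d$ of
these addresses are at most $t$.

By (A7), $z_t$ satisfies $J_j$, and $z_{t+1}$ exists and has the
correct coordinate 0. The intended values of its other coordinates lie
in $Z_t$. By (c), any other value would violate (P3), (P4) or (P5).
This proves (a) for $t+1$.

\begin{claim}
Let $j \leq i \leq d$, and put
$\beta_i = (\alpha_{t+1}(0),\ldots,\alpha_{t+1}(i))$. Every numeral
$w \notin Z_t$ either begins with $\beta_i$, or is below $\alpha_{t+1}$
at an index at most $i$. Consequently, $\LE_i(w,w')$ holds for every
numeral $w'$ which begins with $\beta_i$.
\end{claim}
\begin{proof}[Proof of Claim]
We use induction on $i$. By (b), $w$ is below $\alpha_t$ at some index,
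and this index is at most $j$, because the later coordinates of
$\alpha_t$ vanish. Now $\alpha_{t+1}$ agrees with $\alpha_t$ before
$j$, and $\alpha_{t+1}(j) = \alpha_t(j)-1$. This gives the case
$i = j$.

Assume the claim for $i < d$. We need only consider numerals
$w \notin Z_t$ beginning with $\beta_i$. If $a_{i+1}(w) \notin Z_t$,
then the claim for $i$ gives $\LE_i(a_{i+1}(w),w)$. Since $w$ is a
successor, this violates (P1). So $a_{i+1}(w) = z_p$ for some
$p \leq t = \alpha_{t+1}(i+1)$, as required.
\end{proof}

Let $w \notin Z_{t+1}$ be a numeral, so that $w = s(v)$ for a numeral
$v \notin Z_t$. If $w$ began with $\alpha_{t+1}$, the claim would give
$\LE_d(v,w)$, violating (P2). So, by the claim again, $w$ is below
$\alpha_{t+1}$. This proves (b) for $t+1$.

For (c), let $p \leq t+1$, and let $w \neq z_p$ be a numeral. If
$w = z_q$ with $q \leq t+1$, then the first difference between
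$\alpha_p$ and $\alpha_q$ witnesses $\NE(w,z_p)$. Otherwise, $w$ is
below $\alpha_{t+1}$, and hence below $\alpha_p$, at some index; so
$\LT_d(w,z_p)$ holds.

For (d), Axiom (A3) supplies a cell $c$ with $\at(c,z_0,z_{t+1})$.
Suppose that a cell $c$ satisfies $\at(c,z_p,z_{t+1})$, where
$p \leq t$. We apply (c), now known for $t+1$. By (P6), $c$ does not
satisfy $\last$, so $\nx(c)$ is a cell. By (P7) and (P8),
$\at(\nx(c),z_{p+1},z_{t+1})$ holds. This completes the induction.
\end{proof}

\begin{theorem}
\label{theo:lower}
The combined query-answering and finite query-answering problems for
$\GCp$ are Ackermann-complete. They are Ackermann-hard even for
$\ALCOIF$-sentences with one constant and positive conjunctive queries.
\end{theorem}
\begin{proof}
By Theorem~\ref{theo:upper}, only hardness remains. Given a language in
ACK, take a deterministic machine which halts exactly on the words
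$\xi$ of that language, and does so within $F_\omega(g(|\xi|))$ steps,
where $g$ is primitive recursive. Take the associated tiling system.
From $\xi$, compute its row $\bar{\theta}$, together with a number $d$,
primitive recursive in $|\xi|$, such that
\begin{equation*}
F_\omega(d) \geq c_1 \big(F_\omega(g(|\xi|)) + |\xi| + 1\big).
\end{equation*}
Let $\varphi$ be the conjunction of (A1)--(A7), and let $\psi$ be the
union query formed from (P1)--(P8) and the tiling prohibitions.

If the machine does not halt on $\xi$, then some $L_d$-tiling starts
with $\bar{\theta}$. By Remark~\ref{remark:tiling} and
Lemma~\ref{lma:force}, $\Delta_{\bar{\theta}} \cup \{\varphi,\neg\psi\}$
has a finite model. If the machine halts, there is no such tiling, by
Lemma~\ref{lma:address}. By the same two results, that set then has no
model at all. Lemma~\ref{lma:union} completes the reduction, for both
problems at once.
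\end{proof}

\section{Query-answering with a transitive predicate}
\label{sec:trans}
The addresses of Section~\ref{sec:lower} served to distinguish $z_t$
from every other numeral by a positive formula, and they eventually ran
out. If $Y$ is transitive, a query can inspect the entire chain of
cells belonging to a numeral. That chain can then take the place of the
address, and the induction continues for ever.

\begin{theorem}
\label{theo:undec}
There are a $\SHOIF$-sentence $\varphi$, with one constant, one
transitive predicate and one inclusion between binary predicates, and a
positive conjunctive query $\psi$, such that $\cQ_{\varphi,\psi}$ is
r.e.-complete.
\end{theorem}
\begin{proof}
First-order entailment is r.e. For hardness, take the tiling system of
a machine with an r.e.-complete halting problem. Keep (A1)--(A4) and
the tiling prohibitions, and replace (A5)--(A7) by the following
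axioms.
\begin{description}
\item[(B1)] The predicate $Y$ is transitive, and includes the converse
of $\nx$.
\item[(B2)] Every numeral has an $s$-successor. No $\nx$-value has $o$
as its $X$-value. A new predicate $\mathrm{zero}$ holds of $o$ alone.
\end{description}
Since $Y$ is no longer declared functional, and is included in no
functional relation, these axioms form a $\SHOIF$-sentence. Now put
\begin{align*}
\LT(u,v) &:= \exists c \exists c' (\at(c,u,v) \wedge \nx(c,c')),\\
\NE(u,v) &:= \LT(u,v) \vee \LT(v,u),
\end{align*}
and replace (P1)--(P8) by the prohibitions
\begin{align*}
&\last(c) \wedge \at(c,u,s(v)) \wedge \mathrm{zero}(u) \tag{Q1}\\
&\last(c) \wedge \at(c,s(u),s(v)) \wedge \NE(u,v) \tag{Q2}\\
&X(\nx(c)) \approx s(u) \wedge \NE(u,X(c)). \tag{Q3}
\end{align*}

Suppose that some $\infty$-tiling starts with $\bar{\theta}$. Take its
standard model, let $\mathrm{zero}$ hold of 0, and extend $Y$ so that
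it also relates the cell $(p',q)$ to the cell $(p,q)$ whenever
$p < p'$. The axioms hold. Moreover, $\at(c,u,v)$ still means
$c = (u,v)$, so that $\LT(u,v)$ means $u < v$. Hence all the
prohibitions are obeyed.

Conversely, take any model of the axioms which obeys (Q1)--(Q3). By
(B2), all the $z_t$ exist. We prove the following by induction on $t$:
\begin{quote}
For every numeral $w \notin \{z_p \mid p < t\}$, there is a cell $c$
such that $\at(c,z_t,w)$ holds, and $c$ does not satisfy $\last$ unless
$w = z_t$.
\end{quote}
For $t = 0$, this follows from (A2), (A3) and (Q1). Assume it for
$0, \ldots, t$. Then $\LT(z_t,w)$ holds for all numerals
$w \notin Z_t$, and $\LT(z_p,z_t)$ holds for all $p < t$. Hence
$\NE(w,z_t)$ holds for every numeral $w \neq z_t$.

Let $w \notin Z_t$ be a numeral, and let $c$ be the cell given by the
inductive hypothesis. As $c$ does not satisfy $\last$, there is a cell
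$c' = \nx(c)$. By (B1), we have $Y(c',c)$, and so $Y(c',w)$. By (B2),
$X(c') = s(u)$ for some numeral $u$, and (Q3) forces $u = z_t$. Thus
$\at(c',z_{t+1},w)$ holds. Finally, $w = s(v)$ for some numeral $v$. If
$c'$ satisfies $\last$, then (Q2) forces $v = z_t$, whence
$w = z_{t+1}$. This completes the induction.

The model is therefore complete up to every $t$. If it satisfies
$\Delta_{\bar{\theta}}$, then, by Remark~\ref{remark:tiling}, some
$\infty$-tiling starts with $\bar{\theta}$. So the machine halts on an
input just in case the corresponding data and the axioms entail the
union query formed from the prohibitions. Neither the axioms nor the
query depend on the input, and Lemma~\ref{lma:union} supplies the
required $\varphi$ and $\psi$.
\end{proof}

Theorem~\ref{theo:undec} applies equally to the larger logics
$\mathcal{SHOIN}$, $\mathcal{SHOIQ}$ and $\mathcal{SROIQ}$, and hence
to OWL~DL and OWL~2~DL. It is essential that the query mentions the
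transitive predicate: for $\mathcal{SHOIQ}$, queries whose predicates
include no transitive relation can be answered effectively (Rudolph and
Glimm~\cite{rg10}). Our proof also uses the inclusion in (B1), and
leaves open whether undecidability persists without inclusions between
binary predicates.

\end{document}
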